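\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathsf{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\begin{document}

\title[The largest eigenvalue under an arbitrary variance profile]{Limit theory for the largest eigenvalue of Gaussian matrices with an arbitrary variance profile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the largest eigenvalue of a real symmetric matrix $X$ with independent centered Gaussian entries up to a factor $1+o(1)$, without any structural assumption on the matrix $S$ of variances. An explicit variational quantity $\Lambda(S)$ is shown to satisfy $|\E\|X\|-\Lambda(S)|\le\eps\,\E\|X\|+C_\eps\sigma_*$ for every $\eps>0$, where $\sigma_*^2$ is the largest variance and $C_\eps$ depends only on $\eps$. Thus $\|X\|/\Lambda(S)\to1$ whenever $\|X\|$ obeys a law of large numbers at all. For general profiles the norm was previously known up to a universal constant factor. As an application, we show that band matrices with a large multiple of $\log n$ nonzero entries per row have outliers in dimensions up to five, and none in dimensions six and higher.
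\end{abstract}

\keywords{Random matrix theory, variance profile, largest eigenvalue, spectral norm, large deviations, band matrix}
\subjclass[2010]{60B20, 60F10, 60G15}

\maketitle

\section{Introduction}

The noise in a large data matrix is seldom homogeneous. Measurements differ in their precision, some are missing, and interactions may be confined to the edges of a network. A spectral method can separate a signal from such noise only if the largest eigenvalue of the noise is known, and for this purpose constant factors matter. The basic model is a real symmetric $n\times n$ matrix $X$ whose entries $X_{ij}$, $i\le j$, are independent centered Gaussian variables. The matrix $S$ of variances $s_{ij}=\E X_{ij}^2$ is called the \emph{variance profile}. Our objective is to compute $\|X\|$ from $S$.

We first review what is known. Put
\[
\sigma^2=\max_i\sum_js_{ij},\qquad \sigma_*^2=\max_{i,j}s_{ij}.
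\]
If all variances are equal, then $\|X\|\sim2\sigma$. For a general profile, Bandeira and van Handel \cite{BvH} prove that $\E\|X\|\le(2+\eps)\sigma+C_\eps\sigma_*\sqrt{\log n}$. Lata{\l}a, van Handel and Youssef \cite{LvHY} settle a conjecture of Lata{\l}a by showing that
\begin{equation}\label{lvhy}
\E\|X\|\asymp\sigma+\max_ib_i\sqrt{\log(i+1)}
\end{equation}
up to universal constants, where $b_1\ge\dots\ge b_n$ are the row maxima $\max_j\sqrt{s_{ij}}$ in decreasing order.

Asymptotically exact results for general profiles concern the situation in which the first term of \eqref{lvhy} dominates. The norm is then given by free probability \cite{BBvH,BCSvH}. Sharp tail bounds for the worst profile with given $\sigma$ and $\sigma_*$ are found in \cite{BrvH}. Altschuler, Santos, Tikhomirov and Youssef \cite{ASTY} show that $\sigma_*\sqrt{\log n}\ll\sigma$ is the right scale for the absence of outliers when the rows of $S$ have equal sums.

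When the two terms of \eqref{lvhy} are comparable, the answer depends on the geometry of $S$. This already happens for a matrix supported on a regular graph of degree proportional to $\log n$, the critical case in \cite{BvH}. The corresponding regime of the Erd\H{o}s--R\'enyi graph is understood \cite{ADK,TY}, because there the outliers come from single vertices of high degree. To our knowledge, no formula has been available for a general profile.

We give such a formula for every profile. The broad idea of reducing to independent rare events is shared with the work of Davis, Pfaffel and Stelzer \cite{DPS} on heavy-tailed sample covariance matrices. They replace the matrix by its diagonal, whose entries are independent, and obtain the largest eigenvalue from a large deviation estimate for one diagonal entry. In our setting the diagonal must be enlarged to a block diagonal, and the discarded entries leave behind a deterministic diagonal correction. After these two changes the picture is similar: the largest eigenvalue is a maximum over independent blocks, and each block is governed by a large deviation estimate.

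Several other ideas are borrowed. The discarded entries are controlled with the results of \cite{BBvH,Lehner} and with Gaussian integration by parts as in \cite{HT}. Sorting the rows into levels goes back to \cite{LvHY}. Our large deviation estimate adapts the comparison of quenched and annealed integrals, and the rank-one tilts, of Guionnet and Husson \cite{GH}. These were developed further in \cite{CDG}, where a continuity argument selects the tilt, and in \cite{DGH}, which treats profiles converging on the macroscopic scale. Our blocks need not have any limiting profile.

Section 2 states the results and discusses examples. All proofs are in Section 3.

\section{Main results on Gaussian matrices with a variance profile}

\subsection{A formula for the largest eigenvalue}

We write $\lambda_1$ for the largest eigenvalue. Products, quotients and inequalities of vectors are coordinatewise. The edge predicted by free probability is
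\[
E_0=\inf_{y\in(0,\infty)^n}\max_i\big(1/y_i+(Sy)_i\big)\le2\sigma .
\]
For $E>E_0$, let $m=m(E)$ be the smallest positive solution of the \emph{Dyson equation}
\begin{equation}\label{dyson}
1/m+Sm=E .
\end{equation}
Let $S^\circ$ be the matrix $S$ with its diagonal halved, and put $Q(\psi)=\ip{\psi}{S^\circ\psi}$, so that $\operatorname{Var}\ip{\phi}{X\phi}=2Q(\phi^2)$. With $h(x)=x-\log(1+x)$, the \emph{action} of a vector $\psi\ge0$ is
\[
\cA_E(\psi)=\frac12\sum_ih(\psi_i/m_i)-\frac14Q(\psi).
\]
The \emph{cost} of a set $A\subset[n]=\{1,\dots,n\}$ is
\[
I_E(A)=\inf_{\psi}\ \sup_{r\ge0}\cA_E(r\psi)\in[0,\infty],
\]
where $\psi$ runs over the nonzero nonnegative vectors supported in $A$. Finally, define
\begin{equation}\label{Lambda}
Z(E)=\max_{\mathcal D}\sum_{A\in\mathcal D}e^{-I_E(A)},\qquad
\Lambda(S)=\inf\{E>E_0:\ Z(E)\le1\},
\end{equation}
where $\mathcal D$ runs over the families of disjoint subsets of $[n]$. The function $Z$ is nonincreasing, and $\Lambda(t^2S)=t\Lambda(S)$.

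\begin{theorem}\label{th1}
For every $\eps>0$ there is a constant $C_\eps$ such that, for all $n$ and all variance profiles $S$,
\[
\big|\E\|X\|-\Lambda(S)\big|\le\eps\,\E\|X\|+C_\eps\sigma_* .
\]
The same bound holds for $|\E\lambda_1(X)-\Lambda(S)|$.
\end{theorem}

Gaussian concentration gives $\|X\|=\E\|X\|+O_P(\sigma_*)$. Conversely, $\|X\|\ge\max|X_{ij}|$, so $\|X\|/a\to1$ in probability for constants $a$ forces $\sigma_*=o(a)$. Theorem \ref{th1} therefore covers every case in which there is a law of large numbers.

\begin{corollary}\label{cor1}
Consider any sequence of nonzero variance profiles. If $\sigma_*=o(\Lambda(S))$, then $\|X\|/\Lambda(S)\to1$ and $\lambda_1(X)/\Lambda(S)\to1$ in probability. Otherwise there are no constants $a$ for which $\|X\|/a\to1$ in probability.
\end{corollary}

\subsection{Examples and discussion}

The number $e^{-I_E(A)}$ should be read as the probability that the entries in $A\times A$ create an eigenvalue above $E$. Disjoint sets do so independently, and $\Lambda(S)$ is the level at which one such event is expected.

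If $\sigma_*\sqrt{\log n}=o(\sigma)$, then Lemma \ref{action}(ii) shows that all costs at levels above $E_0+\eps\sigma$ are much larger than $\log n$. Hence $\Lambda(S)\sim E_0$. Next, let $X$ be a direct sum of independent $d\times d$ GOE matrices, with $s_{ij}=(1+\delta_{ij})/d$ in each block. By convexity of $h$ the best vector on a block is constant. The cost of the block is asymptotic to
\[
\frac d2\int_2^E\sqrt{x^2-4}\,dx\qquad(d\to\infty),
\]
which is the large deviation rate of \cite{BDG}. At the other extreme, a vector supported on one coordinate $i$ gives a value close to $1/(2m_i^2s_{ii})$ when $s_{ii}$ is small. This is the cost of a diagonal entry of size $1/m_i$. Formula \eqref{Lambda} accounts for these mechanisms and for all their mixtures.

Rectangular matrices are included. If $M$ has independent centered Gaussian entries, apply Corollary \ref{cor1} to $X=\left(\begin{smallmatrix}0&M\\M^\T&0\end{smallmatrix}\right)$. When $\sigma_*=o(\Lambda(S))$, the largest eigenvalue of the sample covariance matrix $MM^\T$ is asymptotic to $\Lambda(S)^2$.

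Our results are of first order. We do not estimate $C_\eps$, we do not identify the fluctuations, and we treat only Gaussian entries.

\subsection{Homogeneous profiles and band matrices}

Call $S$ \emph{transitive} if it is invariant under a transitive group of permutations of $[n]$. Then $E_0=2\sigma$, the vector $m$ is constant, and the maximum over families disappears.

\begin{theorem}\label{th2}
For nonzero transitive profiles with $n\to\infty$, we have $\|X\|/\Lambda'(S)\to1$ in probability, where
\[
\Lambda'(S)=\inf\{E>2\sigma:\ I_E([n])\ge\log n\}.
\]
\end{theorem}

Consider band matrices on the torus $(\mathbb Z/L\mathbb Z)^D$, so that $n=L^D$. Let $d=(2b+1)^D$, and let $s_{ij}=1/d$ if $|i-j|_\infty\le b$ and $s_{ij}=0$ otherwise.

\begin{corollary}\label{cor2}
Suppose that $n\to\infty$ and $d/\log n\to\alpha\in(0,\infty)$.
\begin{enumerate}
\item[(i)] If $D\le5$, then for every $\alpha$ there is $\delta>0$ such that $P(\|X\|>2+\delta)\to1$.
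\item[(ii)] If $D\ge6$, there is $\alpha_D<\infty$ such that $\|X\|\to2$ in probability whenever $\alpha>\alpha_D$.
\end{enumerate}
\end{corollary}

The critical dimension six also appears in the work of Liu and Zou \cite{LZ} on edge statistics at polynomial bandwidths.

\section{Proofs and auxiliary results}

After some preparation, we estimate the probability that a small block has an outlier in Section \ref{sec:ld}. Section \ref{sec:block} compares a matrix with the one obtained by discarding entries. Section \ref{sec:diag} shows that an outlier is visible on the diagonal of a low power of the matrix, and hence in a small block. The theorems are proved in the last two subsections. Gaussian concentration is used throughout without further comment.

\subsection{Normalization and preliminary estimates}

Write $X=\sum_\alpha\xi_\alpha H_\alpha$, with one standard Gaussian $\xi_\alpha$ for each pair $i\le j$, and put
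\[
\Sigma[G]=\sum_\alpha H_\alpha GH_\alpha=\diag(S\diag G)+(s_{ij}G_{ji})_{i\ne j}.
\]
By Cauchy--Schwarz and the Schur test, the off-diagonal part satisfies
\begin{equation}\label{offdiag}
\|(s_{ij}G_{ji})_{i\ne j}\|\le\sigma\sigma_*\max_i\max(\|Ge_i\|,\|G^\T e_i\|).
\end{equation}
For a deterministic symmetric $M$, the \emph{free model} of $Y=M+X$ is obtained by replacing the $\xi_\alpha$ with free semicircular elements. Besides \eqref{lvhy}, we use the following results of \cite{Lehner} and \cite[Section 2]{BBvH}, specialized to independent entries. The constant $C$ is universal.

\begin{enumerate}
\item[(F1)] The upper edge of the free model is $\lambda_{\rm free}=\inf_{G\succ0}\lambda_1(G^{-1}+M+\Sigma[G])$, and
\[
\E\lambda_1(Y)\le\lambda_{\rm free}+C(\sigma\sigma_*)^{1/2}(\log2n)^{3/4}.
\]
\item[(F2)] Let $\nu_i$ be the spectral measure of the free model at the $i$-th coordinate. For smooth compactly supported $\varphi$,
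\[
|\E\varphi(Y)_{ii}-\nu_i(\varphi)|\le C\sigma^2\sigma_*^2\|\varphi\|_{W^{6,1}}.
\]
\end{enumerate}
If $M=\diag V$, the Stieltjes transforms $g_i(z)=\int(z-x)^{-1}\nu_i(dx)$ solve $1/g=z-V-Sg$. If also $V\ge0$ and $z>\lambda_{\rm free}$, then $g(z)$ is the smallest positive solution. Indeed, iterating $g\mapsto(1+g(V+Sg))/z$ from zero produces its moment series, and every positive solution dominates all iterates.

By \eqref{lvhy} there is a universal $c_*\in(0,1]$ such that $\E\|X\|\le c_*$ implies $\sigma\le1$ and $b_i^2\le1/(4\log(i+1))$. Since $X$ and $-X$ have the same law, $\E\|X\|=\E\lambda_1(X)+O(\sigma_*)$. By scaling, Theorem \ref{th1} reduces to the following claim about sequences of profiles:
\begin{equation}\label{claim}
\text{if }\ \E\|X\|\le c_*\ \text{ and }\ \sigma_*\to0,\ \text{ then }\ \E\lambda_1(X)-\Lambda(S)\to0 .
\end{equation}
We work along such a sequence. Zero rows affect neither $\|X\|$ nor $\Lambda(S)$, and we delete them.

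Let $\omega^0_i=\exp(-1/\max_js_{ij})$. Then $\sum_i\omega^0_i\le e^{-1/(2\sigma_*^2)}\sum_i(i+1)^{-2}\to0$. Put $\omega=\sum_{k\ge0}2^{-k}S^k\omega^0$ and $W_i=-\log\omega_i$. Since $\omega\ge\omega^0$, $\|\omega\|_1\le2\|\omega^0\|_1$ and $S\omega\le2\omega$, we obtain
\begin{equation}\label{weights}
\sum_ie^{-W_i}\to0,\qquad s_{ij}\le1/W_i,\qquad s_{ij}\le2e^{-|W_i-W_j|}.
\end{equation}
In particular $W_*=\min_iW_i\to\infty$.

Fix $\eps\in(0,1/3)$ and a level $E\in[E_0+\eps,4]$. From now on, positive constants $c,C,c_0,c_1,\dots$ depend only on $\eps$. The vector $m=m(E)$ consists of the Stieltjes transforms of the free model of $X$, whose spectrum lies in $[-E_0,E_0]$. Hence $1/4\le m\le1/\eps$, and $w=-dm/dE$ satisfies $m^2\le w\le\eps^{-2}$. Differentiating \eqref{dyson} and applying the Schur test with the vector $w/m$ gives
\begin{equation}\label{gap}
w/m^2-Sw=1,\qquad m^2\cdot Sw\le(1-c_1)w,\qquad\|(m_is_{ij}m_j)\|\le1-c_1 .
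\end{equation}

Let $B\subset[n]$. Let $X'$ be obtained from $X$ by discarding a deterministic symmetric set of entries that includes all entries outside $B\times B$, and let $S'$ be its profile. We call
\[
Y=X'+\diag V,\qquad V=(S-S')m,
\]
viewed as a matrix on $\R^B$, a \emph{reduced matrix} on $B$. Note that $0\le V\le4$, and that $\E\|X'\|\le1$ by Jensen's inequality. The matrix $X$ itself is a reduced matrix.

Taking $G=\diag(m+\delta w)$ in (F1) and using \eqref{gap} shows that $\lambda_{\rm free}\le E-\delta+C\delta^2$ for small $\delta>0$. Thus every reduced matrix satisfies
\begin{equation}\label{freeedge}
\lambda_{\rm free}\le E-c_0\quad\text{and}\quad g(E)=m\ \text{ on }B,
\end{equation}
for some $c_0\le\eps/2$. For the second assertion, $m$ solves the equation for $g(E)$, so $0\le m-g=mg\cdot S'(m-g)\le m^2\cdot S'(m-g)$. Then \eqref{gap} forces $g=m$.

Fix a smooth nondecreasing $\chi$ with bounded derivatives such that $\chi(x)=x$ for $x\le E-c_0/4$ and $\chi(x)\le\min(x,E-c_0/8)$ for all $x$. Put $f=1/(E-\chi)$. Then
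\begin{equation}\label{f}
\nu_i(f)=m_i,\qquad\text{and}\qquad\frac1{z-x}\le f(x)\ \text{ if }z\ge E\text{ and }z-x\ge\eps/4 .
\end{equation}

Let $p=\lceil1/\eps\rceil$. A set $B$ is \emph{$W$-flat} if $s_{ij}\le3^p/W$ for all $i,j\in B$. In statements about $W$-flat sets, $W$ is large and the $o(\cdot)$ terms refer to $W\to\infty$, uniformly in all other data. Choose a constant $K\ge6$ such that $P(\|Y\|>K)\le e^{-3W}$ for all reduced matrices on $W$-flat sets.

\begin{lemma}\label{linear}
Let $Y$ be a reduced matrix on $B$, let $\|\varphi\|_{C^6[-K-1,K+1]}\le C$, and let $a_{ij}$ be deterministic with $|a_{ij}|\le Cs_{ij}$. Put
\[
\Delta=\max_{i\in B}\Big|\sum_{j\in B}a_{ij}\big(\varphi(Y)_{jj}-\nu_j(\varphi)\big)\Big|.
\]
\begin{enumerate}
\item[(i)] $\Delta\to0$ in probability.
\item[(ii)] If $B$ is $W$-flat and $|B|\le e^W$, then $\|Y\|\le K$ and $\Delta\le W^{-0.4}$ with probability $1-O(e^{-3W})$. If $|B|\le W^{1.01}$, then with the same probability $|\tr\varphi(Y)-\sum_j\nu_j(\varphi)|\le W^{0.9}$.
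\end{enumerate}
\end{lemma}

\begin{proof}
We may cut off $\varphi$ outside $[-K,K]$. Let $\beta=\max s'_{ij}$. The map $Y\mapsto\varphi(Y)$ is $C$-Lipschitz in the Hilbert--Schmidt norm. Together with (F2), this gives for every vector $a$
\[
P\Big(\Big|\sum_ja_j\big(\varphi(Y)_{jj}-\nu_j(\varphi)\big)\Big|>C\beta\|a\|_1+x\Big)\le2\exp\Big(-\frac{cx^2}{\beta\|a\|_2^2}\Big).
\]
In (i), row $i$ has $\|a\|_2^2\le C/W_i$. Take $x=\sigma_*^{1/2}$ and sum over $i$ using \eqref{weights}. In (ii), both $\beta$ and $\|a\|_2^2$ are at most $C/W$, so each row fails with probability at most $2\exp(-cW^{1.2})$. For the trace take $a=(1,\dots,1)$.
\end{proof}

We next record properties of the action. Put $\kappa(x)=h(x)-x^2/(2+2x)$. Since $\kappa'(x)=x^2/(2(1+x)^2)$, we have $\kappa(x)\asymp\min(x^3,x)$ for $x\ge0$. The function $\cA_E(r\psi)$ is concave in $r^2$, and by \eqref{gap} it is positive for small $r>0$. If its supremum is finite, we may scale $\psi$ so that it is attained at $r=1$. Then $x=\psi/m$ satisfies
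\begin{equation}\label{nehari}
\sum_i\frac{x_i^2}{1+x_i}=Q(\psi),\qquad\cA_E(\psi)=\frac12\sum_i\kappa(x_i).
\end{equation}

\begin{lemma}\label{action}
\begin{enumerate}
\item[(i)] $I_{E+\eps}(A)\ge(1+\eps/4)I_E(A)$ for every $A$.
\item[(ii)] If $A$ is $W$-flat, then $I_E(A)\ge cW$.
\item[(iii)] If $A$ is $W$-flat and $I_E(A)\le W$, there is $\psi\ge0$ supported in $A$ such that $|\operatorname{supp}\psi|$ and $\|\psi\|_1$ are at most $W^{1.01}$,
\[
\sup_r\cA_E(r\psi)\le I_E(A)+o(W),\qquad\text{and}\qquad\cA_E(R\psi)\le-W/2
\]
for a constant $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{dyson}, $1/m(E+\eps)\ge\eps+1/m\ge(1+\eps/4)/m$. Convexity of $h$ gives $\cA_{E+\eps}\ge(1+\eps/4)\cA_E$.

(ii) Let $\psi$ satisfy \eqref{nehari}. Put $y=x\mathbf 1_{\{x\le c_1/2\}}$ and $a=\|x-y\|_1$. On $A$, the matrix $(m_is_{ij}m_j)$ has entries at most $C/W$ and columns of norm at most $CW^{-1/2}$. By \eqref{nehari} and \eqref{gap},
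\[
(1-c_1/2)\|y\|^2+ca\le(1-c_1)\|y\|^2+C\|y\|aW^{-1/2}+Ca^2/W .
\]
Thus $c\|y\|^2+ca\le Ca^2/W$. As $x\ne0$, we get $a\ge cW$, and $\cA_E(\psi)\ge ca$.

(iii) Choose $\psi$ satisfying \eqref{nehari} with $\cA_E(\psi)\le I_E(A)+1$. Then $\sum_i\min(x_i^3,x_i)\asymp W$. For $r\ge1$,
\[
\frac{d}{dr}\cA_E(r\psi)=-\frac{r(r-1)}2\sum_i\frac{x_i^3}{(1+rx_i)(1+x_i)}\le-c(r-1)W .
\]
So $\cA_E(R\psi)\le-W$ for a constant $R$.

Let $\delta=W^{-0.003}$, $\psi''=\min(\psi,\delta w)$ and $\psi'=\psi-\psi''$. On the support of $\psi'$ we have $x_i\ge\delta/4$. Hence this support has size at most $CW\delta^{-3}$, and $\|\psi'\|_1\le CW\delta^{-2}$. For $r\le R$ put $a=r\psi'/m$ and $b=r\psi''/m\le C\delta$. On the support of $\psi'$, \eqref{gap} gives $S\psi''\le\delta Sw\le(1-c_1)\psi''/m^2$. Using also the norm bound in \eqref{gap},
\[
\tfrac12\big(Q(r\psi)-Q(r\psi')\big)\le(1-c_1)\sum_i(a_ib_i+b_i^2/2),
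\]
while
\[
h(a_i+b_i)-h(a_i)\ge\frac{a_ib_i+b_i^2/2}{1+a_i+b_i}.
\]
Indices with $a_i+b_i\le c_1$ thus contribute nonnegatively to $\cA_E(r\psi)-\cA_E(r\psi')$. The others contribute at least $-C\delta\sum_{x_i>c_1/R}x_i\ge-C\delta W$. So $\cA_E(r\psi')\le\cA_E(r\psi)+o(W)$ on $[0,R]$. By concavity in $r^2$, the vector $\psi'$ has the required properties.
\end{proof}

\subsection{A large deviation result for small blocks}\label{sec:ld}

We need a small net, which we build by Maurey's empirical method. Let $Y$ be a reduced matrix on a $W$-flat set $B$ with $\log|B|\le C\log^3W$. Put $T=(S')^\circ$ and $Q'(v)=\ip{v}{Tv}$. Let $\mathcal P$ be the set of empirical measures of $\lceil W^{0.9}\rceil$ points of $B$, so that $|\mathcal P|=e^{o(W)}$. For $q\in\mathcal P$ define
\begin{equation}\label{net}
\mathcal U(q)=\{u\in\R^B:\ \|u\|=1,\ \|T(u^2-q)\|_\infty\le W^{-1.4}\}.
\end{equation}
These sets cover the unit sphere. Indeed, if the points are sampled from $u^2$, then by Hoeffding's inequality the condition fails with probability at most $2|B|\exp(-cW^{0.1})<1$.

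Now suppose that the index set is $A$, with $|A|\le W^{1.01}$. For $E\le z\le E+8/c_0$ and $g=g(z)$, we have
\[
N_z:=\sum_i\int\log(z-x)\,\nu_i(dx)=-\sum_i\log g_i+\tfrac12\ip{g}{S'g}.
\]
To see this, note that both sides have derivative $\sum_ig_i$ and equal $|A|\log z+o(1)$ as $z\to\infty$. Let $\gamma_z=\bigotimes_iN(0,g_i)$, and define the random measure
\[
\Xi_z(d\phi)=e^{N_z/2}(2\pi)^{-|A|/2}e^{-\ip{\phi}{(z-Y)\phi}/2}\,d\phi\qquad\text{on }\R^A .
\]
Let $\ell_\phi=\exp(\frac12\ip{\phi}{X'\phi}-\frac14Q'(\phi^2))$. This is the density of the law of $Y+T\circ\phi\phi^\T$ with respect to that of $Y$, where $\circ$ is the entrywise product. Since $z-Y=\diag(1/g+S'g)-X'$,
\begin{equation}\label{Xi}
\Xi_z(d\phi)=\ell_\phi\exp\Big(\tfrac14Q'(\phi^2-g)+O\big((\|\phi\|^2+|A|)/W\big)\Big)\gamma_z(d\phi).
\end{equation}
The error term is deterministic and comes from the diagonal of $S'$. By Lemma \ref{linear}(ii), with probability $1-O(e^{-3W})$,
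\begin{equation}\label{det}
|\log\det(z-\chi(Y))-N_z|\le W^{0.9}.
\end{equation}

\begin{proposition}\label{upperLD}
Let $Y$ be a reduced matrix on a $W$-flat set $A$ with $|A|\le W^{1.01}$, and let $I=\min(I_E(A),3W)$. Then $P(\lambda_1(Y)\ge E)\le e^{-I+o(W)}$.
\end{proposition}

\begin{proof}
It suffices to fix $q\in\mathcal P$ and to bound the probability that $\lambda_1(Y)\ge E$ with a top eigenvector $u\in\mathcal U(q)$.

Suppose first that $Q'(q)\le W^{-1.001}$. Then $\operatorname{Var}\ip{v}{Yv}\le CW^{-1.001}$ for all $v\in\mathcal U(q)$. Moreover $\E\lambda_1(Y)\le E-c_0+o(1)$ by (F1) and \eqref{freeedge}. The probability is therefore at most $\exp(-cW^{1.001})$.

Now let $W^{-1.001}<Q'(q)\le C/W$. Put $b=Q'(q)-2W^{-1.2}$ and
\begin{gather*}
\mathcal C=\{v\in\R^A:\ \|T(v-q)\|_\infty\le W^{-1.3},\ \|v\|_1\le W^{0.1}\},\\
F(r,v)=\tfrac12\sum_ih(r|v_i|/m_i)-\tfrac14r^2b .
\end{gather*}
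For $v\in\mathcal C$ we have $b\le Q'(v)\le b+4W^{-1.2}$.

\emph{Choice of a barrier.} Let $J=[W^{0.99},W^{1.01}]$. We claim that $\max_{r\in J}F(r,v)\ge I$ for each $v\in\mathcal C$. Let $r_*$ maximize $F(\cdot,v)$ over $(0,\infty)$. Since $b\le Q(|v|)$, we have $F(r_*,v)\ge I_E(A)\ge cW$. With $x=r|v|/m$,
\[
2r\,\partial_rF=\sum_i\frac{x_i^2}{1+x_i}-r^2b .
\]
As $h(x)\le x^2/(1+x)$, it follows that $F(r_*,v)\le r_*^2b/4$, so $r_*\ge cW$. This proves the claim if $r_*\le W^{1.01}$. Otherwise $\partial_rF\ge0$ at $r=W^{1.01}$. At that point $\sum_ix_i^2/(1+x_i)\ge W^{1.018}$, and therefore
\[
F\ge\tfrac12\sum_i\kappa(x_i)\ge c(W^{1.018}-|A|)\ge3W .
\]
The claim follows. Since $F$ is convex in $v$ and concave in $r^2$, the minimax theorem yields a single $r\in J$ with $\min_{\mathcal C}F(r,\cdot)\ge I$. Put $\mathcal N=\{\phi:\phi^2-m\in r\,\mathcal C\}$.

\emph{The mean of $\Xi_E(\mathcal N)$.} Condition $\gamma_E$ on $\mathcal N$. By convexity, the second moments of the conditioned law are $m+rv$ for some $v\in\mathcal C$. Its relative entropy is $-\log\gamma_E(\mathcal N)$, and this is at least $\frac12\sum_ih(rv_i/m_i)$ because Gaussians maximize entropy. Also $h(x)\ge h(|x|)$. On $\mathcal N$ we have $Q'(\phi^2-m)=r^2b+o(W)$ and $\|\phi\|^2\le CW^{1.11}$. Since $\E\ell_\phi=1$, \eqref{Xi} gives
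\begin{equation}\label{annealed}
\E\,\Xi_E(\mathcal N)\le e^{-I+o(W)} .
\end{equation}

\emph{The value of $\Xi_E(\mathcal N)$ in the presence of an outlier.} Let $G=f(Y)$. Suppose that $\lambda_1(Y)\ge E$ with eigenvector $u\in\mathcal U(q)$, that \eqref{det} holds at $z=E$, and that $\|T(\diag G-m)\|_\infty\le W^{-0.4}$. By Lemma \ref{linear}(ii), the last two conditions fail with probability $O(e^{-3W})$. If $\phi=\phi^\perp+\tau u$ with $\phi^\perp\perp u$, then $\ip{\phi}{(E-Y)\phi}\le\ip{\phi^\perp}{G^{-1}\phi^\perp}$. Keep $Y$ fixed and let $\xi\sim N(0,G)$. As $\|G\|\le C$,
\[
\Xi_E(\mathcal N)\ge c\,e^{N_E/2}(\det G)^{1/2}\int_{\sqrt r}^{\sqrt r+1}P_\xi(\xi^\perp+\tau u\in\mathcal N)\,d\tau .
\]
For $\phi=\xi^\perp+\tau u$ and $\tau'=\tau-\ip{\xi}{u}$,
\[
\phi^2-m-ru^2=(\diag G-m)+(\xi^2-\diag G)+2\tau'\xi u+(\tau'^2-r)u^2 .
\]
The coordinates of $T(\xi^2-\diag G)$ are centered Gaussian quadratic forms with variance at most $C/W$. Those of $T(\xi u)$ are centered Gaussians with variance at most $C/W^2$. Further, $\|Tu^2\|_\infty\le C/W$, and with probability $1-o(1)$ we have $|\tau'^2-r|\le W^{0.55}$ and $\|\phi\|^2\le W^{1.05}$. Using twelfth moments and a union bound over $A$, we obtain $\|T(\phi^2-m-ru^2)\|_\infty\le4W^{-0.4}$ with probability $1-o(1)$. Division by $r\ge W^{0.99}$ shows that $\phi\in\mathcal N$ on this event. Hence $\Xi_E(\mathcal N)\ge e^{-o(W)}$, and Markov's inequality with \eqref{annealed} finishes the proof.
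\end{proof}

The next result is the matching lower bound.

\begin{proposition}\label{lowerLD}
Let $A_0$ be $W$-flat with $I_E(A_0)\le W$. There is $A\subset A_0$ such that the reduced matrix $Y$ on $A$ that retains all entries in $A\times A$ satisfies
\[
P(\lambda_1(Y)\ge E-c_0/2)\ge e^{-I_E(A_0)-o(W)} .
\]
\end{proposition}

\begin{proof}
Take $\psi$ and $R$ from Lemma \ref{action}(iii), and let $A=\operatorname{supp}\psi$. Here $Q'=Q$ on $\R^A$. Let $\eta$ be a standard Gaussian vector independent of $Y$. For $r\in[0,R]$ set $z=E$ and
\[
\phi_i(r)=\begin{cases}\sqrt{m_i+r\psi_i}\,\eta_i,&\psi_i\le W^{1/2},\\
\sqrt{r\psi_i}+\sqrt{m_i}\,\eta_i,&\psi_i>W^{1/2}.\end{cases}
\]
For $r\in[-8/c_0,0]$ set $z=E-r$ and $\phi(r)=\sqrt{g(z)}\,\eta$. Put $\psi^r=\max(r,0)\psi$ and $Y(r)=Y+T\circ\phi(r)\phi(r)^\T$.

\emph{Change of measure.} Fix $r$, and let $\tilde\gamma$ be the law of $\phi=\phi(r)$. We show that with probability $1-O(W^{-0.2})$,
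\begin{equation}\label{typical}
\begin{gathered}
\|\phi\|^2\le W^{1.1},\qquad|Q(\phi^2-g)-Q(\psi^r)|\le W^{0.9},\\
\Big|\log\frac{d\tilde\gamma}{d\gamma_z}(\phi)-\frac12\sum_ih(\psi^r_i/m_i)\Big|\le W^{0.9}.
\end{gathered}
\end{equation}
The vector $\zeta=\phi^2-g-\psi^r$ has independent centered coordinates, and
\[
\E\|\zeta\|^2\le C(|A|+W^{1/2}\|\psi\|_1)\le CW^{1.51}.
\]
This gives the first bound. For the second, $\|T\psi\|_\infty\le CW^{0.01}$, so $\ip{T\psi}{\zeta}$ has variance at most $CW^{1.53}$, while $\E|Q(\zeta)|\le CW^{0.51}$. For the third, put $x=\psi^r/m$. Coordinate $i$ contributes $\frac12(x_i\eta_i^2-\log(1+x_i))$ if $\psi_i\le W^{1/2}$, and $\frac12x_i+\sqrt{x_i}\,\eta_i$ otherwise. There are at most $W^{0.51}$ coordinates of the second kind. So the mean is $\frac12\sum_ih(x_i)+O(W^{0.52})$, and the variance is at most $CW^{1.51}$. This proves \eqref{typical}.

On the event \eqref{typical}, $\|Y(r)-Y\|_{\rm HS}\le C\|\phi\|^2/W\le CW^{0.1}$. Hence $Y(r)$ satisfies \eqref{det}, with $2W^{0.9}$ on the right, whenever $Y$ satisfies \eqref{det}. If a matrix satisfies this weaker bound and has $\lambda_1\le E-c_0/4$, then the total mass of the corresponding measure $\Xi_z$ is at most $e^{o(W)}$. Also, by \eqref{Xi}, on the set \eqref{typical} we have
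\[
\ell_\phi\,\tilde\gamma(d\phi)\le e^{\cA_E(\psi^r)+o(W)}\,\Xi_z(d\phi).
\]
Therefore, for every Borel set $\mathcal E$ of matrices with $\lambda_1\le E-c_0/4$,
\begin{equation}\label{tilt}
P(Y(r)\in\mathcal E)\le e^{\cA_E(\psi^r)+o(W)}P(Y\in\mathcal E)+O(W^{-0.2}).
\end{equation}

\emph{Choice of $r$.} Since $\cA_E(R\psi)\le-W/2$, \eqref{tilt} shows that $\lambda_1(Y(R))>E-c_0/4$ with probability $1-o(1)$. At $r=-8/c_0$ we have $g(z)\le c_0/8$. The Schur test then gives $\|T\circ\phi\phi^\T\|\le\|T\phi^2\|_\infty\le c_0/4$ with probability $1-o(1)$. By (F1) and \eqref{freeedge}, $\lambda_1(Y(-8/c_0))<E-c_0/2$ with probability $1-o(1)$.

On the event $\|\eta\|_\infty\le\log W$ we have $\|Y(r)-Y(r')\|\le W^{0.02}|r-r'|^{1/2}$ for all $r,r'$. So with probability $1-o(1)$, the path $\lambda_1(Y(r))$ spends a time at least $cW^{-0.04}$ in the interval $[E-c_0/2,E-c_0/4]$. By Fubini's theorem there is a deterministic $r$ for which it lies in this interval with probability at least $cW^{-0.04}$. Apply \eqref{tilt} with this $r$.
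\end{proof}

\subsection{Discarding entries}\label{sec:block}

The first lemma shows that small entries may be discarded without lowering the largest eigenvalue much, unless it ends up below $E$.

\begin{lemma}\label{discard}
Let $Y$ be a reduced matrix on a $W$-flat set $B$ with $|B|\le e^W$. Let $Y'$ be the reduced matrix on $B$ obtained by discarding further entries, with profile $S''$, where $\max s''_{ij}\cdot\log^3(2|B|)=o(1)$. Then with probability $1-O(e^{-3W})$,
\[
\E[\lambda_1(Y)\mid Y']\le\max(E,\lambda_1(Y'))+\eps/3 .
\]
\end{lemma}

\begin{proof}
We have $Y=Y'-\diag(S''m)+X''$, where $X''$ is independent of $Y'$. Put $z=\max(E,\lambda_1(Y'))+\eps/4$ and $G=(z-Y')^{-1}$. By \eqref{f}, $G\preceq f(Y')$. Lemma \ref{linear}(ii) and \eqref{offdiag} give $\Sigma''[G]\preceq\diag(S''m)+o(1)$. Use this $G$ in (F1), conditionally on $Y'$.
\end{proof}

In the other direction, no smallness is needed beyond $\sigma_*\to0$.

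\begin{lemma}\label{converse}
\begin{enumerate}
\item[(i)] If $\E\lambda_1(X)\le E-\eps$, then every reduced matrix $Y$ on $[n]$ satisfies $\lambda_1(Y)\le E-\eps/2$ with probability tending to one.
\item[(ii)] $\E\lambda_1(X)\ge E_0-o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $X=X'+X''$, where $X''$ has profile $S''=S-S'$. Let $\varphi$ be smooth, compactly supported and equal to $1/(E-x)$ on $[-K-1,E-2\eps/3]$. Put $G=\varphi(X)$ and $\bar G=\E[G\mid X']$. Call \emph{good} the event that the spectrum of $X$ lies in $[-K,E-3\eps/4]$ and $\|S''(\diag G-m)\|_\infty=o(1)$. By Lemma \ref{linear}(i), with probability tending to one its conditional probability given $X'$ is $1-o(1)$. Fix such an $X'$.

Gaussian integration by parts gives
\[
\E[X''G\mid X']=\E\Big[\sum_\alpha H_\alpha\,\partial_\alpha\varphi(X)\,\Big|\,X'\Big],
\]
where the sum runs over the entries of $X''$. On the good event this sum equals $\Sigma''[G]G=\diag(S''m)G+o(1)$ in operator norm, by \eqref{offdiag}. It is always bounded by $C$ in norm. This follows from Fourier inversion, Duhamel's formula and the bound $\|\sum_\alpha H_\alpha UH_\alpha\|\le1$ for unitary $U$. The matrix $(E-X)G$ is also bounded, and it is the identity on the good event. Hence $\|(E-Y)\bar G-\mathrm{Id}\|=o(1)$. The spectrum of $\bar G$ lies in $[c,4/(3\eps)+o(1)]$, so $E-Y\succeq3\eps/4-o(1)$.

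(ii) Repeat the computation with $X'=0$, with $z=\E\lambda_1(X)+\eps$ in place of $E$, and with $y=\diag\E G\ge c$ in place of $m$. It uses only the concentration of $S\diag G$ around its mean, which was shown in the proof of Lemma \ref{linear}(i). We obtain $y\cdot(z-Sy)=1+o(1)$. Thus $E_0\le z+o(1)$, and $\eps$ is arbitrary.
\end{proof}

To obtain a bound that does not involve $n$, we sort the indices into \emph{levels}: index $i$ has level $l$ if $3^l\le W_i<3^{l+1}$. In the next proof, as in \cite{DPS}, a Gram matrix is close to its diagonal.

\begin{lemma}\label{long}
Let $Y$ be the reduced matrix on $[n]$ obtained by discarding the entries between levels that differ by two or more. Then $\lambda_1(X)\le\max(E,\lambda_1(Y))+2\eps$ with probability tending to one.
\end{lemma}

\begin{proof}
Write $X=Y-\diag V+L+L^\T$, where $L_{ij}=X_{ij}$ if the level of $j$ exceeds that of $i$ by at least two, and $L_{ij}=0$ otherwise. The entries of $L$ are independent of each other and of $Y$. By \eqref{weights}, those in row $i$ have variance at most $2e^{-2W_i}$.

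Put $z=\max(E,\lambda_1(Y))+\eps$ and $G=(z-Y)^{-1}\preceq f(Y)$. Completing a square gives $L+L^\T\preceq G^{-1}+LGL^\T$, so
\[
X\preceq z-\diag V+LGL^\T .
\]
Given $Y$, the mean of $LGL^\T$ is diagonal. By Lemma \ref{linear}(i), it is at most $\diag V+o(1)$ with probability tending to one. The conditional variance of the $(i,i')$ entry is at most
\[
4\|G\|^2\min(e^{-2W_i},e^{-2W_{i'}})\le Ce^{-W_i-W_{i'}}.
\]
By \eqref{weights} these variances sum to $o(1)$. So $LGL^\T$ is within $o_P(1)$ of its conditional mean in the Hilbert--Schmidt norm.
\end{proof}

\subsection{Extremes on the diagonal}\label{sec:diag}

We first extend Proposition \ref{upperLD} to larger sets.

\begin{lemma}\label{ball}
Let $Y$ be a reduced matrix on a $W$-flat set $B$ with $\log|B|\le C\log^3W$. Then
\[
P(\lambda_1(Y)\ge E+\eps)\le\exp\big(-\min(I_E(B),3W)+o(W)\big).
\]
\end{lemma}

\begin{proof}
Fix $q$ in the net \eqref{net}, and let $A=\{i\in B:(Tq)_i>W^{-1.01}\}$. Then $|A|\le W^{1.01}$. Let $Y'$ be the reduced matrix on $B$ obtained by discarding also the entries outside $A\times A$. It is the direct sum of a reduced matrix $Y_A$ on $A$ and of the numbers $(Sm)_i<E$, $i\in B\setminus A$.

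For $u\in\mathcal U(q)$, the variance of $\ip{u}{Yu}$ given $Y'$ is at most $4\max_{i\notin A}(Tu^2)_i\le8W^{-1.01}$. By concentration and Lemma \ref{discard}, with probability $1-O(e^{-3W})$,
\[
\sup_{u\in\mathcal U(q)}\ip{u}{Yu}\le\E[\lambda_1(Y)\mid Y']+\eps/3\le\max(E,\lambda_1(Y_A))+2\eps/3 .
\]
Apply Proposition \ref{upperLD}, use $I_E(A)\ge I_E(B)$, and sum over $q$.
\end{proof}

The next result is the main step toward the upper bound. It says that an outlier must carry a mass of at least $W^{-4}$ at some coordinate, although there may be $e^W$ coordinates.

\begin{proposition}\label{visible}
Let $Y$ be a reduced matrix on a $W$-flat set $B$ with $|B|\le e^W$, and let $\mu_i$ be its spectral measure at the $i$-th coordinate. Suppose that with probability $1-o(W^{-2})$,
\begin{equation}\label{smallmass}
\max_{i\in B}\mu_i([E+2\eps,\infty))\le W^{-4}.
\end{equation}
Then $\E\lambda_1(Y)\le E+4\eps$ for large $W$.
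\end{proposition}

\begin{proof}
Suppose that $\E\lambda_1(Y)>E+4\eps$. Let $(\lambda_a,u_a)$ be the eigenpairs of $Y$ and $P_a=u_au_a^\T$. Put
\[
t=W^2,\qquad\rho=e^{tY}/\tr e^{tY}=\sum_a\rho_aP_a,\qquad U=\diag(w/m).
\]
Let $R_a=r_a(Y)$, where
\[
r_a(x)=\frac{\tanh(t(\lambda_a-x)/2)}{\lambda_a-x},\qquad0\le r_a(x)\le\min\big(t/2,\,|\lambda_a-x|^{-1}\big).
\]
Since $(\rho_a-\rho_b)/(\lambda_a-\lambda_b)=(\rho_a+\rho_b)r_a(\lambda_b)$, the derivative of $\rho$ with respect to $\xi_\alpha$ is
\[
\partial_\alpha\rho=\sum_a\rho_a(P_aH_\alpha R_a+R_aH_\alpha P_a)-t\rho\tr(\rho H_\alpha).
\]
Integrate by parts in $\E\tr(UX'\rho)$. The product $\tr(UH_\alpha\rho)\tr(\rho H_\alpha)$ is a nonnegative multiple of $\rho_{ij}^2$, where $\alpha=(i,j)$. Dropping these terms gives
\begin{equation}\label{ibp}
\E\sum_a\rho_a\Delta_a\le0,\qquad
\Delta_a=\ip{u_a}{\big(UX'-U\Sigma'[R_a]-\Sigma'[R_aU]\big)u_a}.
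\end{equation}

Consider the event on which \eqref{smallmass} holds, $\lambda_1\ge E+3.5\eps$, and Lemma \ref{linear}(ii) holds for $f$ with the weights $s'_{ij}$ and $s'_{ij}U_{jj}$. Its probability is $1-o(W^{-2})$. Let $\lambda_a\ge E+3\eps$. By \eqref{f}, $r_a\le f$ on $(-\infty,E+2\eps)$. Hence $(R_a)_{jj}\le f(Y)_{jj}+W^{-2}$ and $(R_a^2)_{jj}\le C$ for all $j$. With \eqref{offdiag},
\[
\ip{u_a}{\big(U\Sigma'[R_a]+\Sigma'[R_aU]\big)u_a}\le\sum_iu_a(i)^2\big(U_{ii}(S'm)_i+(S'w)_i\big)+o(1).
\]
On the other hand, $X'u_a=(\lambda_a-V)u_a$ and $\lambda_a-V\ge1/m+S'm$. By \eqref{gap},
\[
\Delta_a\ge\sum_iu_a(i)^2\big(w_i/m_i^2-(S'w)_i\big)-o(1)\ge1-o(1).
\]
On the same event, the eigenvalues below $E+3\eps$ have total weight at most $e^{W-t\eps/2}$. In all cases $|\Delta_a|\le C(t+\|X'\|)$. Thus the left side of \eqref{ibp} is at least $1-o(1)$, a contradiction.
\end{proof}

\begin{proposition}\label{onescale}
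Suppose that $E\ge E_0+2\eps$ and $Z(E-\eps)\le1$. Let $Y$ be a reduced matrix on a $W$-flat set $B$ with $|B|\le e^W$. Then $\E\lambda_1(Y)\le E+6\eps$ for large $W$.
\end{proposition}

\begin{proof}
Let $\hat Y$ be obtained from $Y$ by discarding the entries of variance less than $W^{-4}$. The remaining entries form a graph on $B$ of degree at most $W^4$. Let $B_i$ be the ball in this graph with center $i$ and radius $k=\lceil\log^2W\rceil$. Then $\log|B_i|\le C\log^3W$, and each ball meets at most $e^{o(W)}$ others. The balls can therefore be divided into $e^{o(W)}$ families of disjoint sets. By Lemma \ref{action}(i) and (ii) at level $E-\eps$,
\[
\sum_{i\in B}e^{-I_E(B_i)}\le e^{-cW+o(W)}Z(E-\eps)\le e^{-cW/2}.
\]

The principal submatrix $\hat Y|_{B_i}$ is dominated by the reduced matrix on $B_i$ with the same random entries, since the latter has a larger diagonal correction. By Lemma \ref{ball}, with probability $1-O(e^{-c'W})$ we have $\lambda_1(\hat Y|_{B_i})\le E+\eps$ for all $i$, and $\|\hat Y\|\le K$. The diagonal entry $((\hat Y+K)^k)_{ii}$ depends only on $\hat Y|_{B_i}$, so it is at most $(E+\eps+K)^k$. Consequently the spectral measures of $\hat Y$ satisfy
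\[
\mu_i([E+2\eps,\infty))\le\Big(\frac{E+\eps+K}{E+2\eps+K}\Big)^k\le W^{-4}.
\]
Proposition \ref{visible} gives $\E\lambda_1(\hat Y)\le E+4\eps$. Lemma \ref{discard} applies because $W^{-4}\log^3(2|B|)\to0$, and the result follows.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}

We prove \eqref{claim}, writing $\Lambda=\Lambda(S)$.

\emph{Lower bound.} We show that $\E\lambda_1(X)\ge\min(\Lambda,3)-3\eps-o(1)$. If $\Lambda\le E_0+3\eps$, this follows from Lemma \ref{converse}(ii). Otherwise take $E=\min(\Lambda,3)-2\eps\ge E_0+\eps$. Then $Z(E+\eps)>1$. By Lemma \ref{action}(i) there is a family of disjoint sets of finite cost with
\[
\sum_Ae^{-(1+\eps/4)I_E(A)}>1 .
\]
Remove from it every set $A$ that contains an index $i$ with $W_i\le I_E(A)$. As the sets are disjoint, this lowers the sum by at most $\sum_ie^{-W_i}=o(1)$.

By \eqref{weights}, each remaining set $A$ is $W$-flat for $W=I_E(A)$. By Lemma \ref{action}(ii), $I_E(A)\ge cW_*\to\infty$. Proposition \ref{lowerLD} provides a subset of $A$ whose reduced matrix has an eigenvalue at or above $E-\eps/4$ with probability at least $e^{-(1+o(1))I_E(A)}$. These events are independent, and the sum of their probabilities tends to infinity. So at least one of them occurs with probability tending to one.

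Let $Y$ be the block diagonal reduced matrix on $[n]$ that retains exactly the entries within these subsets. Then $\lambda_1(Y)\ge E-\eps/4$ with probability tending to one. Lemma \ref{converse}(i) now shows that $\E\lambda_1(X)>E-\eps$ eventually. Since $\eps$ is arbitrary and $\E\lambda_1(X)\le1$, we conclude that $\Lambda\le\E\lambda_1(X)+o(1)$.

\emph{Upper bound.} Take $E=\Lambda+2\eps$. Then $Z(E-\eps)\le1$, and $E\le4$ eventually by the lower bound. Let $Y$ be the matrix of Lemma \ref{long}, which is block tridiagonal with respect to the levels.

Let $B$ be the union of the levels $l,\dots,l+p-1$, and put $W=3^{l+p}$. By \eqref{weights}, $B$ is $W$-flat and $|B|\le e^W$. If $B$ is nonempty, then $W\ge W_*$. The principal submatrix $Y|_B$ is dominated by a reduced matrix on $B$, so Proposition \ref{onescale} gives
\[
P(\lambda_1(Y|_B)>E+7\eps)\le e^{-cW}.
\]
The sum of these bounds over $l$ tends to zero.

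For each residue $a$ modulo $p$, delete from $Y$ the entries joining levels $l-1$ and $l$ for all $l\equiv a$. The result is a direct sum of matrices $Y|_B$ of the kind just considered. The average of these $p$ matrices differs from $Y$ by at most $2\|Y\|/p$ in norm, and $\|Y\|\le6$ with probability tending to one. By convexity, $\lambda_1(Y)\le E+19\eps$ with probability tending to one. Lemma \ref{long} then gives $\lambda_1(X)\le\Lambda+23\eps$ with probability tending to one. Since $\sigma_*\to0$ and $\eps$ is arbitrary, \eqref{claim} follows. \qed

\subsection{Proofs of Theorem \ref{th2} and Corollary \ref{cor2}}

\begin{proof}[Proof of Theorem \ref{th2}]
Scale so that $\E\|X\|=c_*$. All row maxima are equal, so $s_{ij}\le1/W$ with $W=\log n$. By Theorem \ref{th1} it suffices to show that $\Lambda'-\Lambda\to0$. If $I_E([n])\ge\log n$, then $Z(E)\le1$. Hence $\Lambda\le\Lambda'$.

Suppose that $\Lambda'>\Lambda+3\eps$ along a subsequence, and put $E=\Lambda+\eps$. By Lemma \ref{action}(i), $I_E([n])\le W/(1+\eps/4)$. Lemma \ref{action}(iii) gives a set $A$ with $|A|\le W^{1.01}$ and $I_E(A)\le W/(1+\eps/4)+o(W)$. A uniformly random translate of $A$ under the group meets a given set $B$ with probability at most $|A||B|/n$. So we can choose $n/|A|^2$ disjoint translates greedily. Then $Z(E)\to\infty$, which contradicts $E>\Lambda$.
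\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Here $E=m+1/m$ with a scalar $m\in(0,1)$.

(i) Fix a small $\theta>0$ and let $m=1-\theta^2$. Let $\varphi:\R^D\to[0,1]$ be a nonzero smooth function with compact support, and put $x_i=\theta^2\varphi(\theta i/b)$. For large $n$, and with constants independent of $\theta$,
\[
Q(x)\ge(1-C\theta^2)\|x\|^2,\qquad\theta^2\|x\|^2\asymp\|x\|_3^3\asymp\theta^{6-D}d .
\]
Since $h(y)\le y^2/2-y^3/6$ on $[0,1]$, we obtain $\cA_E(rmx)\le(Cr^2-cr^3)\theta^{6-D}d$ for $r\le\theta^{-2}$. By concavity in $r^2$, it follows that $I_E([n])\le C\theta^{6-D}d$. For $D\le5$ and small $\theta$ this is less than $\log n$. So $\Lambda'\ge E>2$, and Theorem \ref{th2} applies.

(ii) Fix $E>2$. It suffices to show that $I_E([n])\ge c\,d$ for large $n$, where the constants now depend only on $D$. Put $M=m^2S$ and $\Gamma=\sum_{k\ge1}M^k$.

The kernel $S$ is a product of uniform kernels in one dimension, so
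\[
(S^k)_{ij}\le C\big((b\sqrt k)^{-1}+L^{-1}\big)^D .
\]
As $D\ge6$, $m<1$ and $n/d\to\infty$, we get $(M^k)_{ij}\le Cd^{-1}k^{-3}$ for all $k\ge1$ once $n$ is large. Split the series for $\Gamma$ at $k\asymp(dt)^{-1/2}$ and use that $M^k$ has row sums at most one. This gives
\[
\Gamma_{ij}\le C/d,\qquad\#\{j:\Gamma_{ij}>t\}\le Cd^{-1/2}t^{-3/2}.
\]
By the weak Young inequality and interpolation,
\[
\|\Gamma\|_{3/2\to3}\le Cd^{-1/3},\qquad\|\Gamma\|_{1\to3}\le Cd^{-2/3},\qquad\|\Gamma\|_{1\to\infty}\le Cd^{-1}.
\]

Let $\psi$ satisfy \eqref{nehari}, and write $\cA_E(\psi)=\beta d$. From $\sum_ix_i^2/(1+x_i)\le\ip{x}{Mx}$ we see that $M\diag(1+x)$ has spectral radius at least one. Its Perron vector $y$ satisfies $y\le My+M(xy)$, and hence $y\le\Gamma(xy)$. Therefore $\|\diag(\sqrt x)\,\Gamma\diag(\sqrt x)\|\ge1$.

Split $x=x'+x''$ with $x'=x\mathbf 1_{\{x\le1\}}$. By \eqref{nehari}, $\|x'\|_3^3+\|x''\|_1\le C\beta d$. H\"older's inequality now yields
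\begin{align*}
1&\le\|x'\|_3\|\Gamma\|_{3/2\to3}+2\|x'\|_3^{1/2}\|x''\|_1^{1/2}\|\Gamma\|_{1\to3}+\|x''\|_1\|\Gamma\|_{1\to\infty}\\
&\le C(\beta^{1/3}+\beta^{2/3}+\beta).
\end{align*}
Thus $\beta\ge c$. If $\alpha>1/c$, then $\Lambda'\to2$, and Theorem \ref{th2} completes the proof.
\end{proof}

\end{document}
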